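\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\frS}{\mathfrak{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\ox}{\otimes}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\GL}{GL}

\title[Volumes and the Fujiki relation for Hilbert schemes]{Volumes and the Fujiki relation for Hilbert schemes of points}
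\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a smooth complex projective surface and let $S^{[n]}$ be its Hilbert scheme of $n$ points. A divisor class $L$ on $S$ induces a class $L_n$ on $S^{[n]}$. Let $2\delta$ be the class of the divisor of non-reduced subschemes. We determine the volume of $L_n-\delta$ as $n\to\infty$, for every surface $S$. For $L$ of size $O(\sqrt n)$, it equals
$\frac{(2n)!}{2^nn!}\big(\max\{\vol(L)-2n,0\}+o(n)\big)^n$.
So the Fujiki relation for Hilbert schemes of K3 surfaces holds asymptotically on all surfaces, including those of general type. We treat the projective plane first, and then pass to $S$ by means of the moduli spaces of complexes which appear as flips of the Hilbert scheme of the plane.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $S$ be a smooth complex projective surface, and let $n\geq 1$. We write $S^{[n]}$ for the Hilbert scheme of subschemes of length $n$ of $S$, which is smooth and projective of dimension $2n$. A class $L\in N^1(S)_\RR$ induces a class $L_n$ on $S^{[n]}$, pulled back from the symmetric product. The non-reduced subschemes form a divisor, whose class is denoted by $2\delta$.

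A basic problem in the birational geometry of $S^{[n]}$ is to find how many sections the multiples of $L_n-\delta$ have, that is, to compute the volume of this class. If $S$ is a K3 surface, then $S^{[n]}$ is hyperk\"ahler \cite{Bea}, and there is the \emph{Fujiki relation}
\begin{equation}\label{eqn:fujiki}
 (L_n-\delta)^{2n}=\kappa_n\,(L^2-2n+2)^n,\qquad \kappa_n=\frac{(2n)!}{2^n\,n!}\,.
\end{equation}
Boucksom \cite{Bou} deduces the volume function from this relation, and the chambers involved are described in \cite{BM}. For $S=\PP^2$, the effective cone and the birational models are known \cite{ABCH,Hui,LZ1}. For toric surfaces, Cavey \cite{Cav} bounds the Newton--Okounkov bodies, and hence the volumes, from above. For an arbitrary surface, the intersection numbers are given by universal polynomials \cite{EGL}, and the nef cone has been studied in \cite{BFPS,Bol}.

However, intersection numbers are only guaranteed to compute the volume of nef classes, and $L_n-\delta$ is not nef unless $L\cdot C\geq n-1$ for all smooth curves $C\subset S$. On the other hand, $L_n-\delta$ becomes big already when $L$ has size $\sqrt n$. To our knowledge, the volume in this range has not been determined for any surface of general type, even asymptotically. We solve this asymptotic problem for all surfaces. Guided by \eqref{eqn:fujiki}, define $Q_n(L)\geq 0$ by
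$$
 \vol(L_n-\delta)=\kappa_n\,Q_n(L)^n ,
$$
and put $x_+=\max\{x,0\}$.

\begin{theorem}\label{thm:main}
Let $S$ be any smooth complex projective surface. Then, as $n\to\infty$,
$$
 Q_n(L)=\big(\vol(L)-2n\big)_+ +o(n),
$$
uniformly for $L/\sqrt n$ in any bounded subset of $N^1(S)_\RR$.
\end{theorem}

No positivity is required of $L$, and the limit depends on $(S,L)$ only through the number $\vol(L)$. By differentiating, we also find that the movable intersection products of $S^{[n]}$ are asymptotically given by the Beauville--Bogomolov form (Corollary \ref{cor:BB}).

\medskip

We obtain Theorem \ref{thm:main} from the following finer statement along ample rays. The order of its error term cannot be improved.

\begin{theorem}\label{thm:ample}
Let $A$ be an ample divisor on $S$, and let $R>0$. There is a constant $C$ such that
$$
 \big|\,Q_n(tA)-(t^2A^2-2n)_+\big|\leq C\sqrt n ,
$$
for all $n\geq 1$ and all $0\leq t\leq R\sqrt n$.
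\end{theorem}

The proof compares $S$ with $\PP^2$ in both directions. Taking leading forms of sections at finitely many points bounds the volumes for a surface from above by those for $\PP^2$. This is in the spirit of the arguments of Biran and Ro\'e for Seshadri constants \cite{Bir,Roe}. Applied to a quartic K3 surface, it yields a lower bound for $\PP^2$. A matching upper bound comes from estimating the volume of Cavey's polytope.

The main step is the lower bound for $S$, where sections have to be constructed. The volume of a movable class on $(\PP^2)^{[m]}$ is a degree on a \emph{flip} of $(\PP^2)^{[m]}$, and these flips are moduli spaces $M$ of stable complexes \cite{ABCH,BMW,LZ1}. We choose a finite map $S\to\PP^2$ of degree $d$, and attach to each subscheme of length $dm$ of $S$ a complex of rank $d$ on $\PP^2$. As in \cite{AK}, semi-invariants of quiver representations then give sections on $S^{[dm]}$. When the subscheme concentrates near one fibre, the rescaled complex tends to a direct sum of $d$ ideal sheaves. Therefore these sections recover the whole degree of $M^d$.

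\section{Volumes and Hilbert schemes}\label{sec:volumes}

\subsection{Volumes}

Let $X$ be a smooth projective variety of dimension $N$. The volume of a divisor $D$ is
$$
 \vol(D)=\lim_{k\to\infty}\frac{N!\,h^0(X,kD)}{k^N}\,.
$$
It extends to a continuous function on $N^1(X)_\RR$, homogeneous of degree $N$, which equals $D^N$ for nef $D$. It does not decrease when a pseudoeffective class is added, and $\vol^{1/N}$ is concave on the pseudoeffective cone (see \cite[Sections 2.2 and 11.4]{Laz}). By \cite[Theorem A]{BFJ}, for $D$ big and $D'$ arbitrary,
\begin{equation}\label{eqn:BFJ}
 \frac{d}{ds}\Big|_{s=0}\vol(D+sD')=N\,\langle D^{N-1}\rangle\cdot D',
\end{equation}
where $\langle D^{N-1}\rangle$ is the movable intersection product. On a surface, $\langle D\rangle$ is the positive part of the Zariski decomposition of $D$.

\begin{lemma}\label{lem:zeros}
Suppose that $N$ sections of $\cO(D)$ have at least $\nu$ isolated common zeros outside the base locus of $|D|$. Then $\vol(D)\geq\nu$.
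\end{lemma}

\begin{proof}
Resolve the base ideal by a map $\mu:X'\to X$ which is an isomorphism outside the base locus. Then $\mu^*D=P+F$, with $F$ the fixed part and $P$ globally generated. The given sections define $N$ sections of $\cO(P)$ with at least $\nu$ isolated common zeros. By \cite[Section 12.2]{Ful}, $P^N\geq\nu$. So $\vol(D)\geq\vol(P)\geq \nu$.
\end{proof}

\subsection{Sections on Hilbert schemes}

For a vector bundle $F$ on $S$, let $F^{[n]}$ be the bundle on $S^{[n]}$ with fibre $H^0(F|_Z)$ at $Z$. We have
\begin{equation}\label{eqn:taut}
 c_1(F^{[n]})=c_1(F)_n-\rk(F)\,\delta
\end{equation}
(see \cite{EGL}). Let $\Delta_{ij}\subset S^n$, $i<j$, be the diagonals.

\begin{definition}
For a line bundle $L$ on $S$ and $k\geq 0$, we denote by $W_n(S,L,k)$ the space of sections $f\in H^0(S^n,L^{\boxtimes n})=H^0(L)^{\ox n}$ such that:
\begin{itemize}
\item $\sigma^*f=\mathrm{sgn}(\sigma)^kf$, for all $\sigma\in\frS_n$;
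\item $f$ vanishes to order at least $k$ along every $\Delta_{ij}$.
\end{itemize}
We set $W_0(S,L,k)=\CC$.
\end{definition}

There is a standard isomorphism
$$
 H^0(S^{[n]},L_n-k\delta)\cong W_n(S,L,k).
$$
Indeed, let $S^n_*\subset S^n$ be the set where at most one pair of points coincides. Outside a subset of codimension $2$, $S^{[n]}$ is the quotient by $\frS_n$ of the blow-up of $S^n_*$ along the diagonals. Evaluation at the $n$ points identifies the pull-back of $\det\cO^{[n]}$ with the ideal of the exceptional divisor, twisted by the sign character.

It is convenient to use the normalization
\begin{equation}\label{eqn:vn}
 v_n(S,L)=\frac{\vol(L_n-\delta)}{(2n)!}=\frac{Q_n(L)^n}{2^n\,n!}\,,\qquad v_0(S,L)=1.
\end{equation}
For a rational class $L$, we have $v_n(S,L)=\lim k^{-2n}\dim W_n(S,kL,k)$, where $k$ runs over sufficiently divisible integers.

\begin{lemma}\label{lem:basic}
The following hold.
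\begin{enumerate}
\item If $L'-L$ is pseudoeffective, then $Q_n(L)\leq Q_n(L')$.
\item If $L$ is a big rational class with positive part $P$, then $Q_n(tL)=Q_n(tP)$, for all $t\geq0$.
\item $Q_{n+1}(L)^{n+1}\leq (n+1)\vol(L)\,Q_n(L)^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) holds because $(L'-L)_n$ is pseudoeffective. For (2), we may assume by continuity and rescaling that $t=1$. For divisible $k$, we have $H^0(kL)=s\cdot H^0(kP)$, where $s$ is an equation of $k(L-P)$. The section $s^{\boxtimes n}$ is symmetric and does not vanish identically on any $\Delta_{ij}$. So multiplication by it identifies $W_n(S,kP,k)$ with $W_n(S,kL,k)$. Finally, the inclusion $W_{n+1}(S,kL,k)\subset W_n(S,kL,k)\ox H^0(kL)$ gives $v_{n+1}\leq \frac12\vol(L)\,v_n$, which is (3).
\end{proof}

\subsection{K3 surfaces}

The next statement is a direct consequence of \cite{Bou}.

\begin{proposition}\label{prop:K3}
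Let $X$ be a K3 surface, $m\geq 2$, and let $L\in N^1(X)_\RR$ be ample. Then $Q_m(L)\geq L^2-2m+2$.
\end{proposition}

\begin{proof}
Let $q$ be the Beauville--Bogomolov form of $X^{[m]}$, so that $D^{2m}=\kappa_m\,q(D)^m$ for all classes $D$. Take $D=L_m-\delta$. Then $q(D)=L^2-2m+2$, which we may suppose positive. As $q(D,L_m)>0$, the class $D$ lies in the positive cone. By \cite[Section 4]{Bou}, it is pseudoeffective, and its divisorial Zariski decomposition $D=P+N$ satisfies $q(P,N)=0$, $q(N)\leq0$ and $\vol(D)=P^{2m}$. Therefore $\vol(D)=\kappa_m\,q(P)^m\geq\kappa_m\,q(D)^m$.
\end{proof}

\section{Moduli spaces of complexes on $\PP^2$}\label{sec:complexes}

\subsection{Beilinson complexes}\label{subsec:beilinson}

Fix an integer $j\geq 0$. A \emph{Beilinson complex} of type $\alpha=(\alpha_0,\alpha_1,\alpha_2)$ is a complex
\begin{equation}\label{eqn:monad}
 V_0\ox\cO(-j-2)\to V_1\ox\cO(-j-1)\to V_2\ox\cO(-j)
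\end{equation}
on $\PP^2$, placed in degrees $-1,0,1$, with $\dim V_i=\alpha_i$. Let
$$
 F_0=\cO(j-1),\qquad F_1=\Omega^1(j+1),\qquad F_2=\cO(j).
$$
These bundles have ranks $1,2,1$, degrees $j-1,\,2j-1,\,j$, and no higher cohomology. Suppose that $E$ is a bounded complex such that each $E\ox F_i$ has hypercohomology only in degree $1$. By \cite{Bei}, $E$ is quasi-isomorphic to a complex \eqref{eqn:monad} with $V_i=H^1(E\ox F_i)$, whose differentials are induced by the morphisms $F_0\to F_1\to F_2$. Conversely, any complex \eqref{eqn:monad} has this vanishing property.

We shall use this for complexes $E=[\cO^{\oplus d}\to T]$, in degrees $0$ and $1$, where $T$ is a sheaf of finite length.

\begin{definition}
The complex $E=[\cO^{\oplus d}\to T]$ is \emph{admissible} if the map $H^0(\cO(j))^{\oplus d}\to H^0(T(j))$ is injective.
\end{definition}

Both $F_0$ and $F_1$ are subsheaves of direct sums of copies of $\cO(j)$. So for admissible $E$ the three maps $H^0(F_i)^{\oplus d}\to H^0(T\ox F_i)$ are injective. Hence $E$ determines a Beilinson complex, with
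\begin{equation}\label{eqn:Vi}
 V_i=\coker\big(H^0(F_i)^{\oplus d}\to H^0(T\ox F_i)\big).
\end{equation}
This construction commutes with direct sums. In an algebraic or holomorphic family with $T$ flat, admissibility is an open condition, and over the admissible locus the $V_i$ form vector bundles and \eqref{eqn:monad} is a family of complexes.

\subsection{Moduli spaces}

Let $R(\alpha)$ be the affine scheme of complexes \eqref{eqn:monad} with $V_i=\CC^{\alpha_i}$. The group $\prod\GL(\alpha_i)$ acts on it. Let $\theta\in\ZZ^3$ satisfy $\sum\theta_i\alpha_i=0$. A \emph{semi-invariant of weight $\theta$} is a regular function $f$ on $R(\alpha)$ with $f(g\cdot x)=\prod\det(g_i)^{\theta_i}f(x)$. On the base of any family of Beilinson complexes, it defines a section of
\begin{equation}\label{eqn:det}
 \textstyle\bigotimes_i(\det V_i)^{\theta_i}.
\end{equation}

A complex is \emph{$\theta$-semistable} if $\sum\theta_i\beta_i\geq0$ whenever it has a Beilinson subcomplex of type $\beta$. Direct sums of $\theta$-semistable complexes are $\theta$-semistable. By King's theorem \cite{Kin}, a complex is $\theta$-semistable if and only if some semi-invariant, of weight a positive multiple of $\theta$, does not vanish on it. The quotient $M_\theta(\alpha)$ of the semistable locus is projective. After replacing $\theta$ by a sufficiently divisible multiple, we have that:
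\begin{itemize}
\item the semi-invariants of weight $\theta$ have no common zero on the semistable locus;
\item \eqref{eqn:det} descends to an ample line bundle $\cL_\theta$ on $M_\theta(\alpha)$.
\end{itemize}

\subsection{Flips of the Hilbert scheme}\label{subsec:flips}

Let $H$ be the class of a line in $\PP^2$. Fix $m\geq 5$ and a rational number
\begin{equation}\label{eqn:t}
 t>\sqrt{2m}+1.
\end{equation}

\begin{lemma}\label{lem:movable}
The class $tH_m-\delta$ lies in the interior of the movable cone of $(\PP^2)^{[m]}$.
\end{lemma}

\begin{proof}
The Picard group has basis $H_m,\delta$, and $H_m$ is globally generated. So it is enough to see that $|eH_m-\delta|$ has no fixed component, for $e=\lceil\sqrt{2m}\,\rceil<t$. Let $Z'$ consist of $m-1$ general points. As $e(e+1)/2\geq m$, we have $H^1(I_{Z'}(e-1))=0$. Thus $I_{Z'}$ is $e$-regular, and $I_{Z'}(e)$ is globally generated. Therefore any subscheme $Z\supset Z'$ of length $m$ imposes independent conditions on curves of degree $e$, and so it is not a base point of $\det\cO(e)^{[m]}$. These $Z$ are parametrized by the blow-up of $\PP^2$ at $Z'$. The classes $H_m$ and $\delta$ restrict to independent classes on this surface, so it meets every non-zero effective divisor.
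\end{proof}

Consider the polynomial
$$
 p(u)=\tfrac12u^2-\big(t+\tfrac32\big)u+m .
$$
We have $p(0)>0$, and \eqref{eqn:t} gives $p(\sqrt{2m}-2)<7-\frac52\sqrt{2m}<0$. So the smaller root $u_0$ of $p$ satisfies $0<u_0<\sqrt{2m}-2$. From now on, $j\geq0$ is the integer with $j<u_0\leq j+1$. Then
\begin{equation}\label{eqn:j}
 h^0(\cO(j))=\tfrac12(j+1)(j+2)\leq m-1 .
\end{equation}
For a sufficiently divisible integer $r>0$, we set
$$
 \alpha_i=m\rk(F_i)-h^0(F_i),\qquad \theta=r\,\big(p(j+2),\,-p(j+1),\,p(j)\big).
$$
A direct computation gives
\begin{equation}\label{eqn:theta}
 \sum\theta_i\alpha_i=0,\qquad \sum\theta_i\rk(F_i)=r,\qquad \sum\theta_i\deg(F_i)=rt .
\end{equation}

By \cite[Sections 7 and 8]{ABCH} and \cite[Section 4]{BMW}, $M_\theta(\alpha)$ is the moduli space of Bridgeland semistable objects of Chern character $(1,0,-m)$, for the stability conditions on the semicircle of centre $-t-\frac32$ and right endpoint $-u_0$. Li and Zhao prove that, as the centre moves, these spaces run the minimal model program of $(\PP^2)^{[m]}$, the centre $-t-\frac32$ corresponding to the class $tH_m-\delta$. In the interior of the movable cone the wall-crossings are flips. In view of Lemma \ref{lem:movable}, their result takes the following form.

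\begin{theorem}[\cite{LZ1}, see also \cite{LZ2}]\label{thm:LZ}
For all but finitely many rational $t$ satisfying \eqref{eqn:t}, $M=M_\theta(\alpha)$ is a smooth irreducible projective variety of dimension $2m$. There is an open set $U\subset(\PP^2)^{[m]}$ on which $Z\mapsto I_Z$ defines an open immersion $U\to M$, and the complements of $U$ in $(\PP^2)^{[m]}$ and in $M$ have codimension at least $2$.
\end{theorem}

We call these values of $t$ \emph{generic}. For $Z\in U$, the complex $I_Z=[\cO\to\cO_Z]$ is admissible. By \eqref{eqn:taut}, \eqref{eqn:Vi} and \eqref{eqn:theta}, the restriction of $\cL_\theta$ to $U$ has class $r(tH_m-\delta)$. Sections on $U$ extend to both compactifications, and $\cL_\theta$ is ample. Hence, for generic $t$,
\begin{equation}\label{eqn:degree}
 \cL_\theta^{2m}=r^{2m}\,(2m)!\;v_m(\PP^2,tH).
\end{equation}

\section{Degeneration to the tangent planes}\label{sec:degeneration}

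Our first comparison bounds the volumes for $S$ from above.

\begin{proposition}\label{prop:degeneration}
Let $A$ be a divisor on $S$, let $p_1,\ldots,p_d\in S$ be distinct points, and let $\mu\geq1$ be an integer. Suppose that, for all $e\geq1$, no non-zero section of $eA$ vanishes to order greater than $\mu e$ at every $p_a$. Then, for $t\geq0$,
$$
 v_n(S,tA)\leq\sum_{n_1+\cdots+n_d=n}\ \prod_{a=1}^d v_{n_a}(\PP^2,\mu tH).
$$
\end{proposition}

\begin{proof}
By continuity, it is enough to prove that, for all $e,k\geq1$,
\begin{equation}\label{eqn:dims}
 \dim W_n(S,eA,k)\leq\sum_{n_1+\cdots+n_d=n}\ \prod_{a=1}^d\dim W_{n_a}(\PP^2,\mu eH,k).
\end{equation}
We view $H^0(\PP^2,\mu eH)$ as the space of polynomials in $x,y$ of degree at most $\mu e$. Choose coordinates $x,y$ and a trivialization of $A$ at each $p_a$. Taylor expansion gives embeddings
$$
 H^0(eA)\subset\bigoplus_{a=1}^d\CC[[x,y]],\qquad
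 H^0(eA)^{\ox n}\subset\bigoplus_{\ba\in\{1,\ldots,d\}^n}\CC[[x_1,y_1,\ldots,x_n,y_n]].
$$
The \emph{leading form} of a non-zero element of either direct sum is its non-zero homogeneous part of lowest total degree. The leading forms of the elements of a finite-dimensional subspace span a space of the same dimension.

Choose a basis of $H^0(eA)$ whose leading forms are linearly independent. By hypothesis, these have degree at most $\mu e$. Their $n$-fold tensor products are again linearly independent, so they span the leading forms of $H^0(eA)^{\ox n}$. Therefore, if $(f_\ba)$ is the leading form of some $f\in W_n(S,eA,k)$, then:
\begin{itemize}
\item each $f_\ba$ has degree at most $\mu e$ in each pair $(x_i,y_i)$;
\item the collection $(f_\ba)$ transforms by $\mathrm{sgn}^k$ under $\frS_n$;
\item if $a_i=a_l$ with $i\neq l$, then $f_\ba\in(x_i-x_l,y_i-y_l)^k$, because this ideal is homogeneous.
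\end{itemize}
By the second property, the collection is determined by the $f_\ba$ with $\ba$ non-decreasing. If such an $\ba$ takes $n_a$ times the value $a$, the three properties say that $f_\ba\in\bigotimes_aW_{n_a}(\PP^2,\mu eH,k)$. This proves \eqref{eqn:dims}.
\end{proof}

\section{The case of the projective plane}\label{sec:plane}

We now bound $Q_m(tH)$ on both sides, beginning with the lower bound.

\begin{proposition}\label{prop:plane-lower}
For $S=\PP^2$, $m\geq2$ and $t>0$, we have $Q_m(tH)\geq t^2-2m+2$.
\end{proposition}

\begin{proof}
Let $X\subset\PP^3$ be a quartic whose Picard group is generated by the hyperplane class $A$. By \cite[Proposition 1]{Ste}, the Seshadri constant of $A$ at a very general point $p\in X$ is at least $\lfloor\sqrt{A^2}\rfloor=2$. So a curve in $|eA|$ has multiplicity at most $eA^2/2=2e$ at $p$. Proposition \ref{prop:degeneration}, with $d=1$ and $\mu=2$, gives $v_m(\PP^2,tH)\geq v_m(X,\frac t2A)$. Now apply Proposition \ref{prop:K3}.
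\end{proof}

Step 1 of the next proof is due to Cavey \cite{Cav}. We include the short argument in the form that we need.

\begin{proposition}\label{prop:plane-upper}
For $S=\PP^2$, $m\geq1$ and $t\geq0$, we have $Q_m(tH)\leq\big((t+2)^2-2m\big)_+$.
\end{proposition}

\begin{proof}
We may assume that $t$ is positive and rational.

\medskip\noindent\textbf{Step 1.}
Let $f\in W_m(\PP^2,eH,k)$ be non-zero, and write $f=\sum_u g_u(x)\,y^u$, where $x=(x_1,\ldots,x_m)$ and $y=(y_1,\ldots,y_m)$. Let $u$ be the lexicographically largest exponent with $g_u\neq0$. The set of exponents is stable under $\frS_m$, so $u_1\geq\cdots\geq u_m$. Also, $g_u$ has degree at most $e-u_i$ in $x_i$. We claim that
\begin{equation}\label{eqn:divides}
 (x_i-x_l)^{(k-u_i+u_l)_+}\ \text{ divides }\ g_u,\qquad\text{for } i<l .
\end{equation}

Let $f'$ be the sum of the terms of $f$ which have degree $u_h$ in $y_h$ for all $h\neq i,l$, and total degree $u_i+u_l$ in $y_i,y_l$. The ideal $J=(x_i-x_l,y_i-y_l)^k$ is homogeneous for these gradings, so $f'\in J$. By the maximality of $u$ and by symmetry, the exponents of $y_i$ and $y_l$ in $f'$ are at most $u_i$, hence at least $u_l$. So $f'=(y_iy_l)^{u_l}f''$, where $f''$ has degree $u_i-u_l$ in $y_i,y_l$. As $J$ is primary, $f''\in J$. Expand $f''$ in the variables $y_i-y_l$ and $y_l$. The coefficient of $(y_i-y_l)^s$ is divisible by $(x_i-x_l)^{(k-s)_+}$, and it vanishes for $s>u_i-u_l$. This proves \eqref{eqn:divides}.

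Filtering by the leading exponent $u$, we get
$$
 \dim W_m(\PP^2,eH,k)\leq\sum_{e\geq u_1\geq\cdots\geq u_m\geq0}\ \prod_{i=1}^m\Big(e+1-u_i-\sum_{l\neq i}(k-|u_i-u_l|)_+\Big)_+ .
$$
Put $e=tk$ and $z_i=t+1-u_i/k$, and let $k\to\infty$. Writing $\Lambda(z)=(1-|z|)_+$, we obtain
\begin{equation}\label{eqn:integral}
 m!\;v_m(\PP^2,tH)\leq\int_{[1,t+1]^m}\prod_{i=1}^m\Big(z_i-\sum_{l=1}^m\Lambda(z_i-z_l)\Big)_+dz .
\end{equation}
Note that the inner sum now includes the term $l=i$.

\medskip\noindent\textbf{Step 2.}
We estimate the integrand. Let $T=(t+2)^2$, fix $z$, and let $N(s)$ be the number of indices $i$ with $z_i\in[s-1,s]$. This function is supported in $[1,t+2]$ and has integral $m$. The number $\Lambda(z_i-z_l)$ is the measure of the set of $s$ such that $[s-1,s]$ contains both $z_i$ and $z_l$. Using this and the Cauchy--Schwarz inequality,
$$
 \sum_{i,l}\frac{\Lambda(z_i-z_l)}{z_i}\geq\int_1^{t+2}\frac{N(s)^2}{s}\,ds\geq\frac{m^2}{\int_1^{t+2}s\,ds}\geq\frac{2m^2}{T}\,.
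$$
Suppose that the integrand of \eqref{eqn:integral} is non-zero at $z$. Then the $m$ numbers $1-\sum_l\Lambda(z_i-z_l)/z_i$ are positive, and their mean is at most $1-2m/T$. By the inequality of arithmetic and geometric means, the integrand is everywhere at most
$$
 z_1\cdots z_m\,(1-2m/T)_+^m .
$$
The integral of $z_1\cdots z_m$ is at most $(T/2)^m$. So $2^m\,m!\;v_m(\PP^2,tH)\leq(T-2m)_+^m$, as required.
\end{proof}

\section{Finite covers of the projective plane}\label{sec:covers}

Throughout this section, $A$ is a very ample divisor on $S$ and $d=A^2$. A general projection gives a finite morphism
$$
 \pi:S\to\PP^2,\qquad\pi^*H=A,
$$
of degree $d$. Fix an affine chart $\CC^2\subset\PP^2$ such that $\pi$ is \'etale over the origin, and let $\pi^{-1}(0)=\{p_1,\ldots,p_d\}$.

\begin{proposition}\label{prop:upper}
For $n\geq 1$ and $t\geq0$, we have $Q_n(tA)\leq\big(d(t+2)^2-2n\big)_+$.
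\end{proposition}

\begin{proof}
Let $\Gamma\in|eA|$. The preimage of a general line through $0$ contains all the $p_a$, and has no component in common with $\Gamma$. So $\sum_a\mathrm{mult}_{p_a}\Gamma\leq ed$, and Proposition \ref{prop:degeneration} applies with $\mu=1$. Together with Proposition \ref{prop:plane-upper} and \eqref{eqn:vn}, it gives
$$
 Q_n(tA)^n\leq\sum_{n_1+\cdots+n_d=n}\frac{n!}{n_1!\cdots n_d!}\prod_{a=1}^d(T-2n_a)_+^{n_a},\qquad T=(t+2)^2 .
$$
By the inequality of the means, any non-zero product in this sum is at most $\big(T-\frac2n\sum n_a^2\big)^n\leq(T-2n/d)_+^n$. The multinomial coefficients add up to $d^n$.
\end{proof}

Now we turn to the lower bound. The equation of the line at infinity trivializes $A$ near the points $p_a$. Fix an integer $c\geq0$ and sections $s_1,\ldots,s_d\in H^0(cA)$ such that, in this trivialization,
\begin{equation}\label{eqn:sb}
 s_a(p_a)=1,\qquad s_b(p_a)=0\quad\text{for } b\neq a .
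\end{equation}
The induced map $\cO_{\PP^2}^{\oplus d}\to\pi_*\cO_S(cA)$ is an isomorphism near $0$, so it is injective.

For $\epsilon\in\CC^*$, let $\pi_\epsilon:S\to\PP^2$ be the composition of $\pi$ with the automorphism of $\PP^2$ which extends $z\mapsto z/\epsilon$. To each $Z\in S^{[n]}$, we attach the complex
$$
 E^\epsilon_Z=\big[\,\cO_{\PP^2}^{\oplus d}\xrightarrow{\ (s_1,\ldots,s_d)\ }(\pi_\epsilon)_*\cO_Z(cA)\,\big].
$$
Take $n=dm$ with $m\geq5$, and let $t,j,\alpha,r,\theta$ be as in Section \ref{subsec:flips}. If $E^\epsilon_Z$ is admissible, its Beilinson complex has type $d\alpha$, by \eqref{eqn:Vi}.

\begin{lemma}\label{lem:extend}
Fix $\epsilon\in\CC^*$. The set $\Omega\subset S^{[n]}$ where $E^\epsilon_Z$ is admissible has complement of codimension at least $2$. The line bundle \eqref{eqn:det} on $\Omega$ extends to a line bundle on $S^{[n]}$ of class
$$
 D=r\big((t+c)A_n-\delta\big),
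$$
and every semi-invariant of weight $\theta$ on $R(d\alpha)$ defines a global section of it.
\end{lemma}

\begin{proof}
The map $H^0(\cO(j))^{\oplus d}\to H^0(S,(j+c)A)$, $(h_b)\mapsto\sum\pi_\epsilon^*(h_b)\,s_b$, is injective. By \eqref{eqn:j}, its image is a linear system of curves of projective dimension at most $d(m-1)-1\leq n-2$. A subscheme $Z$ lies outside $\Omega$ if and only if it is contained in one of these curves. The subschemes of length $l$ supported at a given point form a family of dimension $l-1$ \cite{Bri}. So those of length $n$ supported on a given curve form a family of dimension $n$. Hence $\dim(S^{[n]}\setminus\Omega)\leq2n-2$.

By \eqref{eqn:Vi} and the projection formula, the bundle $V_i$ on $\Omega$ is the quotient of $(\pi_\epsilon^*F_i\ox\cO_S(cA))^{[n]}$ by a trivial subbundle. So \eqref{eqn:taut} gives
$$
 c_1(V_i)=\big(\deg(F_i)+c\rk(F_i)\big)A_n-\rk(F_i)\,\delta ,
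$$
and $\sum\theta_i\,c_1(V_i)=D$, by \eqref{eqn:theta}. Since $S^{[n]}$ is smooth, line bundles and their sections extend across $S^{[n]}\setminus\Omega$.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $m\geq5$, and let $t\geq\sqrt{2m}+1$ be a real number. Then
$$
 v_{dm}\big(S,(t+c)A\big)\geq v_m(\PP^2,tH)^d .
$$
\end{proposition}

\begin{proof}
By continuity, we may assume that $t$ is rational and generic. Let $n=dm$, and let $U\subset M$ be as in Theorem \ref{thm:LZ}. Choose $r$ divisible enough that there are semi-invariants $f_0,\ldots,f_N$ of weight $\theta$ on $R(d\alpha)$ with no common zero on the semistable locus.

\medskip\noindent\textbf{Step 1.}
Pull back the $f_l$ by the direct sum map $R(\alpha)^d\to R(d\alpha)$. This gives sections of $\cL_\theta^{\boxtimes d}$ on $M^d$. They have no common zero, as direct sums of semistable complexes are semistable. So they define a morphism
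$$
 \varphi:M^d\to\PP^N,\qquad\varphi^*\cO(1)=\cL_\theta^{\boxtimes d}.
$$
By \eqref{eqn:degree}, the degree of this line bundle is
\begin{equation}\label{eqn:nu}
 \nu=\frac{(2n)!}{((2m)!)^d}\,\big(\cL_\theta^{2m}\big)^d=r^{2n}\,(2n)!\;v_m(\PP^2,tH)^d .
\end{equation}
Let $U_0\subset U$ be the dense open set of reduced subschemes contained in $\CC^2$, and let $g_1,\ldots,g_{2n}$ be general linear combinations of the $f_l$. By Bertini's theorem, the divisors $\{g_i=0\}$ of $M^d$ meet transversally in exactly $\nu$ points $\xi_1,\ldots,\xi_\nu$, all of which lie in $U_0^d$.

\medskip\noindent\textbf{Step 2.}
We move these points into $S^{[n]}$. Let $\psi_a$ be the local inverse of $\pi$ with $\psi_a(0)=p_a$. We take the $\psi_a$ to be defined on a common ball, and to have disjoint images. Let $B\subset U_0^d$ be a union of small disjoint balls around the $\xi_h$. A point of $B$ is a tuple $\bZ=(Z_1,\ldots,Z_d)$ with $Z_a=\{z_{a1},\ldots,z_{am}\}\subset\CC^2$, and the $z_{ai}$ are bounded coordinates on each ball. For small $\epsilon\neq0$, the map
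$$
 \iota_\epsilon:B\to S^{[n]},\qquad\bZ\mapsto\{\psi_a(\epsilon z_{ai})\, ;\, 1\leq a\leq d,\ 1\leq i\leq m\},
$$
is an open holomorphic embedding.

Since $\pi_\epsilon(\psi_a(\epsilon z))=z$, the complex $E^\epsilon_{\iota_\epsilon(\bZ)}$ is isomorphic to
$$
 E(\epsilon,\bZ)=\Big[\,\cO^{\oplus d}\to\bigoplus_{a=1}^d\cO_{Z_a}\Big],\qquad
 (h_b)_b\mapsto\Big(\sum_{b=1}^d h_b(z_{ai})\,s_b\big(\psi_a(\epsilon z_{ai})\big)\Big)_{a,i}.
$$
This formula is holomorphic in $(\epsilon,\bZ)$ also at $\epsilon=0$. By \eqref{eqn:sb},
$$
 E(0,\bZ)=I_{Z_1}\oplus\cdots\oplus I_{Z_d},
$$
which is admissible and semistable. Therefore $E(\epsilon,\bZ)$ is admissible near each point $(0,\xi_h)$, and its Beilinson complex varies holomorphically there.

\medskip\noindent\textbf{Step 3.}
Fix $h$, and choose $l$ such that $f_l$ does not vanish at $\xi_h$. The quotients $g_i/f_l$ do not depend on the bases of the spaces $V_i$. Evaluating them on $E(\epsilon,\bZ)$, we get a holomorphic map
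$$
 G(\epsilon,\bZ)=(g_1/f_l,\ldots,g_{2n}/f_l)\in\CC^{2n},
$$
defined near $(0,\xi_h)$. By Step 1, $G(0,\cdot)$ has a non-degenerate zero at $\xi_h$. By the implicit function theorem, for small $\epsilon$ the map $G(\epsilon,\cdot)$ has a non-degenerate zero $\xi_h(\epsilon)$ near $\xi_h$.

Fix one $\epsilon\neq0$ small enough for all $h$. By Lemma \ref{lem:extend}, the $g_i$ and the $f_l$ define global sections of a line bundle of class $D$ on $S^{[n]}$. The $\nu$ distinct points $\iota_\epsilon(\xi_h(\epsilon))$ are isolated common zeros of $g_1,\ldots,g_{2n}$. They are not base points, since some $f_l$ is non-zero at each of them. Lemma \ref{lem:zeros} gives
$$
 r^{2n}\,(2n)!\;v_n\big(S,(t+c)A\big)=\vol(D)\geq\nu ,
$$
and we conclude by \eqref{eqn:nu}.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

We combine the bounds of Sections \ref{sec:plane} and \ref{sec:covers}, first for ample classes and then in general.

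\begin{proof}[Proof of Theorem \ref{thm:ample}]
Rescaling $t$, we may suppose that $A$ is very ample. Let $d$ and $c$ be as in Section \ref{sec:covers}. Note that they depend neither on $n$ nor on $t$. The implied constants below depend only on $d,c,R$, and we may take $n$ large. By Proposition \ref{prop:upper},
$$
 Q_n(tA)\leq(dt^2-2n)_++4d(t+1),
$$
which is the upper bound.

For the lower bound, let $m=\lceil n/d\rceil$ and $n'=dm$, so that $n\leq n'<n+d$. If $t-c<\sqrt{2m}+1$, then $(dt^2-2n)_+=O(\sqrt n)$, and there is nothing to prove. Otherwise, put
$$
 x=d\big((t-c)^2-2m\big)=dt^2-2n+O(\sqrt n).
$$
We have $1\leq x=O(n)$. The number $n'!/(m!)^d$ is the largest of at most $(n'+1)^d$ multinomial coefficients whose sum is $d^{n'}$. So Propositions \ref{prop:lower} and \ref{prop:plane-lower}, together with \eqref{eqn:vn}, give
$$
 Q_{n'}(tA)^{n'}\geq\frac{n'!}{(m!)^d}\,\Big(\frac xd\Big)^{n'}\geq(n'+1)^{-d}\,x^n .
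$$
Applying Lemma \ref{lem:basic}(3) $n'-n$ times, we have $Q_{n'}(tA)^{n'}\leq(n'dt^2)^d\,Q_n(tA)^n$. Taking $n$-th roots,
$$
 Q_n(tA)\geq x\,\Big(1-O\Big(\frac{\log n}{n}\Big)\Big)=dt^2-2n+O(\sqrt n).
$$
As $Q_n(tA)\geq0$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let
$$
 \Phi_n(L)=\frac1n\,Q_n(\sqrt n\,L),\qquad\Phi(L)=(\vol(L)-2)_+ .
$$
We have to see that $\Phi_n\to\Phi$ locally uniformly on $N^1(S)_\RR$. By Theorem \ref{thm:ample}, there is convergence at every ample rational class. Fix an ample divisor $A$, a class $L$, and $\eta>0$.

Choose a big rational class $L'$ such that $L'-L$ is ample and $\vol(L')<\vol(L)+\eta$. This is possible also when $L$ is not big, since the volume is continuous and vanishes on the boundary of the big cone. Let $P'$ be the positive part of $L'$. For a small rational $s>0$, the class $A'=P'+sA$ is ample, and $(A')^2<\vol(L)+\eta$. By Lemma \ref{lem:basic},
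$$
 \Phi_n(L)\leq\Phi_n(L')=\Phi_n(P')\leq\Phi_n(A').
$$
Therefore $\limsup\Phi_n(L)\leq\Phi(L)+\eta$.

For the opposite inequality, we may suppose that $L$ is big. Choose a big rational class $L''$ such that $L-L''$ is ample and $\vol(L'')>\vol(L)-\eta$. Write its positive part as $P''=A_0+E$, with $A_0$ ample and $E$ effective, both rational. For a small rational $s>0$, the class $A''=P''-sE=(1-s)P''+sA_0$ is ample, and $(A'')^2>\vol(L)-\eta$. As $L-A''$ is pseudoeffective, $\Phi_n(L)\geq\Phi_n(A'')$. So $\liminf\Phi_n(L)\geq\Phi(L)-\eta$.

This proves pointwise convergence. Finally, given $s>0$, every class $L_1$ in a neighbourhood of $L$ satisfies $\Phi_n(L-sA)\leq\Phi_n(L_1)\leq\Phi_n(L+sA)$, for all $n$. Since $\Phi$ is continuous, the convergence is locally uniform.
\end{proof}

On a hyperk\"ahler manifold of dimension $2n$, the Fujiki relation implies that $D^{2n-1}\cdot D'/D^{2n}=q(D,D')/q(D)$. This identity also holds asymptotically for all surfaces.

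\begin{corollary}\label{cor:BB}
Let $L,L'\in N^1(S)_\RR$ and $a\in\RR$. Suppose that $\vol(L)>2$, and let $P$ be the positive part of $L$. Put $D=\sqrt n\,L_n-\delta$ and $D'=\sqrt n\,L'_n-a\delta$. Then $D$ is big for large $n$, and
$$
 \lim_{n\to\infty}\frac{\langle D^{2n-1}\rangle\cdot D'}{\vol(D)}=\frac{P\cdot L'-2a}{P^2-2}\,.
$$
\end{corollary}

\begin{proof}
For $s$ near $0$, consider
$$
 \phi_n(s)=\frac1{\sqrt n}\Big(\frac{\vol(D+sD')}{\kappa_n}\Big)^{1/2n}=(1+as)\,\Phi_n\Big(\frac{L+sL'}{1+as}\Big)^{1/2}.
$$
By Theorem \ref{thm:main}, $\phi_n$ converges uniformly, on a fixed interval around $0$, to the positive function
$$
 \phi(s)=\big(\vol(L+sL')-2(1+as)^2\big)^{1/2}.
$$
So for large $n$ the classes $D+sD'$ are big, and $\phi_n$ is concave on this interval. All these functions are differentiable, by \eqref{eqn:BFJ}, and concavity implies that $\phi_n'(0)\to\phi'(0)$. By \eqref{eqn:BFJ} again, the two quotients in the statement are $\phi_n'(0)/\phi_n(0)$ and $\phi'(0)/\phi(0)$.
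\end{proof}

Note that the error term in Theorem \ref{thm:ample} has the optimal order. Take $S=\PP^2$ and $n=(e+1)(e+2)/2$. The class $eH_n-\delta$ is effective, being that of the divisor of subschemes which lie on a curve of degree $e$. So $Q_n(tH)^{1/2}$ is concave for $t\geq e$. Proposition \ref{prop:plane-lower} gives $Q_n((e+3)H)\geq3e+9$, and hence
$$
 Q_n((e+1)H)\geq\frac{e+3}3>\frac{\sqrt{2n}}3\,,
$$
whereas $((e+1)^2-2n)_+=0$.

We finish by pointing out two limits of the method. It does not identify the term of order $\sqrt n$, since our two comparisons with $\PP^2$ shift the parameter $t$ by different constants. Also, when $H^1(\cO_S)\neq0$, the space $N^1(S^{[n]})_\RR$ contains further classes, coming from symmetric correspondences of $S$. Our results concern the subspace spanned by $\delta$ and the classes $L_n$, which is the whole of $N^1(S^{[n]})_\RR$ when $H^1(\cO_S)=0$.

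\end{document}
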